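# Bounded solutions of Hodge systems in all critical spaces, by dual regularization and outer approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Bourgain–Brezis problem asks whether every form $v$ in a critical function space $X$ can be replaced by a bounded form $u\in X$ with $du=dv$. We prove this for every degree $1\le l\le n-1$ in $\dot B^{n/p}_{p,q}$ and $\dot F^{n/p}_{p,q}$, for all $0<p<\infty$ and $0<q\le\infty$, and in the critical Sobolev–Lorentz spaces. The statement fails for $p=\infty$, $q>1$. Away from the endpoint, one bounded solution inherits all the Besov and Triebel–Lizorkin regularity of $v$ at once. We also extend the weak-$\ell^1$ theorem for wavelet coefficients of BV functions to all cocanceling constraints.

## 1. Introduction

Let $n\ge2$ and $1\le l\le n-1$. Let $X$ be a space on $\mathbb R^n$ that scales like $L^\infty$. The Bourgain–Brezis problem asks whether every $l$-form $v\in X$ admits $u\in X\cap L^\infty$ with $du=dv$. The case $l=n-1$ is the equation $\operatorname{div}u=f$.

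### Previous results

Bourgain and Brezis [4, 5] solved the problem in $\dot W^{1,n}$ and asked about the other critical Sobolev spaces [5, Open Problem 2]. Maz'ya [15] treated $\dot H^{n/2}$ with $l=1$. The best results since then are the following.

| Space | Range | Source |
|---|---|---|
| $\dot F^{n/p}_{p,q}$ | $1<p,q<\infty$ and $p>n-l$ | Bousquet–Russ–Wang–Yung [7], after [6] |
| $\dot F^{n/p}_{p,2}$ | $1<p<\infty$ | Dai–Deng–Shi–Wu–Yang [11] |
| $\dot F^{n/p}_{p,q}$ | $1<p\le q\le2$ | Arsénio [2], after [1] |
| $\dot B^{n/p}_{p,q}$ | $1\le q\le p\le2$ | Arsénio [2], after [1] |

See also [10] for spaces obtained by real interpolation. Open Problem 1.3 of [7] asks whether the restriction $p>n-l$ can be removed. The weaker problem, in which $u$ need not belong to $X$, was treated by Van Schaftingen [20], and at the endpoint by Hernandez–Spector [12] and Stolyarov [18].

### New results

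Let $A=A(D)$ be a homogeneous differential operator with constant real coefficients, acting on functions with values in a Euclidean space $E$. Let $U$ be the open set of $\xi\neq0$ at which $A(\xi)$ has maximal rank. We assume

$$\text{the spaces }\ker A(\xi),\ \xi\in U,\ \text{span }E.\tag{S}$$

The operator $d$ on $l$-forms satisfies (S): it has constant rank, and $dx_i\wedge dx_I=0$ for $i\in I$. Homogeneous spaces and the equation $Au=Av$ are understood modulo polynomials.

**Theorem 1.** *Assume (S). Let $X$ be one of the following spaces:*

- *$\dot B^{n/p}_{p,q}$ or $\dot F^{n/p}_{p,q}$, with $0<p<\infty$ and $0<q\le\infty$;*
- *$\{v:|D|^{n/p}v\in L^{p,q}\}$, with $1<p<\infty$ and $1\le q\le\infty$.*

*For every $v\in X$ there is $u$ with $Au=Av$ and $\|u\|_\infty+\|u\|_X\le C\|v\|_X$.*

This settles the problem on both scales and answers the part of [7, Open Problem 1.3] on Hodge systems. We do not address the part on approximation. Cases outside the table include the Slobodeckij spaces $\dot B^{n/p}_{p,p}$ with $2<p\le n-l$, Besov spaces with $q>p$, and all endpoints $q=\infty$.

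For example, every $f\in L^{n,\infty}(\mathbb R^n)$ equals $\operatorname{div}u$ for some $u$ with
$$\|u\|_\infty+\|\nabla u\|_{L^{n,\infty}}\le C\|f\|_{L^{n,\infty}}.\tag{1.1}$$

Let $\Delta_k$ be the Littlewood–Paley operators of §2. For $a>0$ put
$$\Delta_k^*v(x)=\sup_y\,(1+2^k|x-y|)^{-a}|\Delta_kv(y)|.$$

**Theorem 2.** *Assume (S), and let $1\le r<\infty$ and $a>0$. For every $v\in\dot B^{n/r}_{r,r}$ there is $u$ with $Au=Av$ and*
$$\|u\|_\infty\le C\|v\|_{\dot B^{n/r}_{r,r}},\qquad |\Delta_ku(x)|\le C\sum_{|j-k|\le1}\Delta_j^*v(x)\quad\text{for all }k,x.$$
*This one $u$ satisfies $\|u\|_Y\le C_Y\|v\|_Y$ for every $Y=\dot B^s_{p,q}$, and every $Y=\dot F^s_{p,q}$ with $p<\infty$, whenever $s\in\mathbb R$ and $\min(p,q)>n/a$.*

A homogeneous operator $\mathcal L(D)$ is *cocanceling* if $\bigcap_{\xi\ne0}\ker\mathcal L(\xi)=\{0\}$ [20]. For a finite $E$-valued measure $\mu$ with total variation $\|\mu\|$, and a dyadic cube $Q$ of side $2^{-k}$, put
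$$\mu_Q=|Q|\sup_Q|\Delta_k\mu|.$$

**Theorem 3.** *If $\mathcal L(D)$ is cocanceling and $\mathcal L(D)\mu=0$, then for all $\lambda>0$,*
$$\#\{Q:\mu_Q>\lambda\}\le C\|\mu\|/\lambda .$$
*The same holds for the coefficients of $\mu$ against $L^\infty$-normalized, compactly supported Lipschitz wavelets.*

For gradients this is the theorem of Cohen–DeVore–Petrushev–Xu [9] and Cohen–Dahmen–Daubechies–DeVore [8]. To my knowledge the general case is new.

### Method

Two parts of the proof resemble ideas that Meyer and Schiemann [16] use for optimal control in BV.

The first is *dual regularization*. The total variation $\sup_{|\varphi|\le1}\langle\varphi,\mu\rangle$ is replaced by a monotone family of smaller functionals, obtained by subtracting $\frac\varepsilon2a[\varphi,\varphi]$ inside the supremum. We use one such functional at each scale and telescope. In §4 the penalty is quadratic, as in [16]. In §5 we instead use a homogeneous functional that smooths the test field.

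The second is *outer approximation*. A norm constraint is treated as an infinite family of linear cuts, imposed finitely many at a time. For the constraint $\|u\|_\infty\le\Lambda$, the multipliers of finitely many cuts form a measure. The estimates of §§4–5 apply to that measure.

Two further devices are due to Stolyarov. One is to bound a first moment along the path of heaviest dyadic children [19]. The other is to telescope $L^1$ norms of the heat extension [18], following the martingale model in [3].

## 2. Preliminaries

Fix a radial Schwartz function $\psi$ such that $\hat\psi\ge0$ is supported in $\{\frac12\le|\xi|\le2\}$ and $\sum_k\hat\psi(2^{-k}\xi)^2=1$ for $\xi\ne0$. Put $\Delta_kv=2^{kn}\psi(2^k\cdot)*v$. The quasi-norms of $\dot B^s_{p,q}$ and $\dot F^s_{p,q}$ are those of $(2^{ks}\Delta_kv)_k$ in $\ell^q(L^p)$ and $L^p(\ell^q)$.

Let $\mathcal D_k$ be the half-open dyadic cubes of side $2^{-k}$, and let $\mathcal D=\bigcup_k\mathcal D_k$. A cube $Q$ has centre $x_Q$, side $\ell(Q)$ and concentric dilates $tQ$. Its descendants of generation $j$ form the set $\mathrm{ch}_j(Q)$. For $Q\in\mathcal D_k$ put $v_Q=\sup_Q|\Delta_kv|$.

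Fix an exponent $L\ge2n+3$, to be taken larger when needed. Constants may depend on $L$. For a nonnegative family $(\alpha_Q)$ and $Q\in\mathcal D_k$ put
$$\tilde\alpha_Q=\sum_{P\in\mathcal D_k}\rho_{QP}\,\alpha_P,\qquad \rho_{QP}=(1+2^k|x_Q-x_P|)^{-L}.$$
This operation is symmetric, and $\alpha\le\tilde\alpha$ and $\tilde{\tilde\alpha}\lesssim\tilde\alpha$. It is bounded on $\ell^p(\mathcal D_k)$ if $L\min(1,p)>n$.

We use four standard facts.

- **(F1)** [17] If $a>n/p$, then $\|\Delta_k^*v\|_p\lesssim\|\Delta_kv\|_p$. Hence $\|(v_Q)\|_{\ell^p(\mathcal D_k)}\lesssim2^{kn/p}\|\Delta_kv\|_p$. If $p<\infty$ and $a>n/\min(p,q)$, replacing $\Delta_k$ by $\Delta_k^*$ gives an equivalent quasi-norm on $\dot F^s_{p,q}$.
- **(F2)** [13] Let $r<\infty$. Then $\dot F^{n/p}_{p,q}\hookrightarrow\dot B^{n/r}_{r,r}$ for $r>p$ and all $q\le\infty$. Also $\dot B^{n/p}_{p,q}\hookrightarrow\dot B^{n/r}_{r,r}$ for $r\ge\max(p,q)$.
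- **(F3)** [14] There are $2^n$ dyadic grids such that every cube $B$ lies in a cube $B'$ of one of them with $\ell(B')\le6\ell(B)$.
- **(F4)** The Hardy–Littlewood maximal operator $\mathcal M$ is bounded on $L^{p,q}$ for $1<p<\infty$ and $0<q\le\infty$.

**The kernel.** Assume (S). Let $\Pi(\xi)$ be the orthogonal projection onto $\ker A(\xi)$. It is smooth and even on $U$. Choose an even function $0\le\eta\in C_c^\infty(U\cap\{\frac12<|\xi|<2\})$ that is positive at finitely many points whose kernels span $E$. Then $G_0=(2\pi)^{-n}\int\eta\Pi$ is positive definite.

Define $\hat K=\eta\Pi G_0^{-1}$. Then $K$ is a real matrix-valued Schwartz function with
$$K(0)=I,\qquad AK=0.$$
For a measure $\mu$ and $Q\in\mathcal D_k$ put
$$t_Q=\max_{c\in\overline Q}\Big|\int K(2^k(y-c))^{T}\,d\mu(y)\Big|.$$

## 3. Outer approximation

**Lemma 4.** *Let $(v_Q)$ be bounded, and let $(\gamma_Q)$ be bounded and nonnegative. Suppose that for each $N$ there is $N'$ such that every finitely supported measure $\mu$ satisfies*
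$$\sum_{|k|\le N}\sum_{Q\in\mathcal D_k}v_Q\mu_Q\le\Lambda\|\mu\|+\sum_{|k|\le N'}\sum_{Q\in\mathcal D_k}\gamma_Qt_Q.\tag{3.1}$$
*Then there is $u$ with $\|u\|_\infty\le\Lambda$, $Au=Av$ and*
$$|\Delta_k(u-v)|\lesssim\sum_{|j-k|\le1}\Gamma_j,\qquad\text{where}\quad\Gamma_j(x)=\sum_{P\in\mathcal D_j}\frac{\gamma_P}{(1+2^j|x-x_P|)^{L}}.\tag{3.2}$$

*Proof.* Fix $N$ and put $v^N=\sum_{|k|\le N}\Delta_k^2v$. Let $\mathcal C_j$ be the set of continuous $w$ with spectrum in $2^j\operatorname{supp}\hat K$ that satisfy $Aw=0$ and $|w|\le C_0\Gamma_j$. Here $C_0$ is a large constant depending on $K$ and $L$.

Each $\Gamma_j$ is bounded. By Bernstein's inequality and the Arzelà–Ascoli theorem, the convex set $\mathcal C=\sum_{|j|\le N'}\mathcal C_j$ is compact for locally uniform convergence.

Given a finitely supported $\mu$, choose for each $Q\in\mathcal D_j$ a point $c_Q\in\overline Q$ and a unit vector $e_Q$ with $t_Q=\langle K(2^j(\cdot-c_Q))e_Q,\mu\rangle$. Then
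$$w=\sum_{|j|\le N'}\sum_{Q\in\mathcal D_j}\gamma_QK(2^j(\cdot-c_Q))e_Q$$
belongs to $\mathcal C$, and $\langle w,\mu\rangle$ is the last sum in (3.1). Moreover $\langle v^N,\mu\rangle=\sum_{|k|\le N}\int\Delta_kv\cdot\Delta_k\mu$ is at most the left side of (3.1). Therefore
$$\min_{w\in\mathcal C}\,\langle v^N-w,\mu\rangle\le\Lambda\|\mu\|.\tag{3.3}$$

The constraint $\|v^N-w\|_\infty\le\Lambda$ is the intersection of the closed cuts $e\cdot(v^N-w)(x)\le\Lambda$, over $x\in\mathbb R^n$ and $|e|=1$. Suppose finitely many cuts $(x_i,e_i)$ have no common point in $\mathcal C$. Then the compact convex set
$$\big\{\big(e_i\cdot(v^N-w)(x_i)-\Lambda\big)_i:\ w\in\mathcal C\big\}$$
misses the closed negative orthant. Separation gives $\lambda_i\ge0$ such that
$$\sum_i\lambda_i\,e_i\cdot(v^N-w)(x_i)>\Lambda\sum_i\lambda_i\qquad\text{for all }w\in\mathcal C.$$
This contradicts (3.3) for $\mu=\sum_i\lambda_ie_i\delta_{x_i}$. By compactness, some $w^N\in\mathcal C$ satisfies all the cuts.

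Let $u$ be a weak-$*$ limit in $L^\infty$ of a subsequence of $v^N-w^N$. For fixed $k$ and large $N$ we have $\Delta_kv^N=\Delta_kv$. So $\Delta_k(v-u)$ is the pointwise bounded limit of $\Delta_kw^N$. Only the components of $w^N$ with $|j-k|\le1$ contribute, and this gives (3.2). Finally, $A\Delta_k(u-v)=0$ for all $k$, so $Au=Av$. ∎

## 4. Quadratic dual regularization

Let $\sigma=|\mu|$. For a cube $B$ put
$$W(B)=\min_{c\in\mathbb R^n}\frac1{\ell(B)}\int_B|y-c|\,d\sigma(y).$$
This measures how far $\sigma|_B$ is from a point mass. If $B\subset B'$, then $\ell(B)W(B)\le\ell(B')W(B')$.

**Lemma 5.** *For $j\ge0$ and $\lambda>0$,*
$$\#\{Q\in\mathcal D:W(2^jQ)>\lambda\}\lesssim2^{jn}\|\mu\|/\lambda.$$

*Proof.* First work in one dyadic grid. For $\varphi$ constant on the cubes of generation $k$, put $a_k[\varphi,\varphi]=2^{kn}\int\varphi^2$. Maximizing over such $\varphi$, define the dual regularized total variation
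$$\mathrm{TV}_{k,\varepsilon}=\max_{|\varphi|\le1}\Big(\int\varphi\,d\sigma-\frac\varepsilon2a_k[\varphi,\varphi]\Big)=\sum_{Q\in\mathcal D_k}h(\sigma(Q)).$$
Here $h(t)=t^2/(2\varepsilon)$ for $t\le\varepsilon$, and $h(t)=t-\varepsilon/2$ for $t\ge\varepsilon$. Thus $0\le\mathrm{TV}_{k,\varepsilon}\le\|\mu\|$.

The function $h$ is convex with $h(0)=0$, hence superadditive. Also $h(s+t)-h(s)-h(t)=\varepsilon/2$ for $s,t\ge\varepsilon$. So every $Q\in\mathcal D_k$ contributes a nonnegative amount to $\mathrm{TV}_{k,\varepsilon}-\mathrm{TV}_{k+1,\varepsilon}$. It contributes at least $\varepsilon/2$ if two of its children have mass at least $\varepsilon$. Telescoping shows that the whole grid has at most $2\|\mu\|/\varepsilon$ such cubes.

Let $\beta(Q)$ be $\sigma(Q)$ minus the mass of a heaviest child. If $\beta(Q)>\lambda$, then two children have mass at least $2^{-n}\lambda$. Hence $\#\{\beta>\lambda\}\lesssim\|\mu\|/\lambda$.

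Put $Q^0=Q$, and let $Q^{i+1}$ be a heaviest child of $Q^i$. Taking $c\in\bigcap_i\overline{Q^i}$ gives
$$W(Q)\le\sqrt n\sum_{i\ge0}2^{-i}\beta(Q^i).$$
So $W(Q)>\lambda$ forces $\beta(Q^i)\gtrsim2^{i/2}\lambda$ for some $i$. For each $i$ the map $Q\mapsto Q^i$ is injective. Summing over $i$ gives $\#\{W>\lambda\}\lesssim\|\mu\|/\lambda$ in any dyadic grid.

Finally, apply (F3) to $B=2^jQ$. We have $W(B)\le6W(B')$, and each $B'$ arises from $O(2^{jn})$ cubes $Q$. ∎

Let $\nu_Q$ be the supremum of $|\int\varphi\,d\mu|$ over real functions $\varphi$ that vanish outside $3Q$ and have Lipschitz constant at most $1/\ell(Q)$. A partition of unity shows that every bounded Lipschitz $\varphi$ satisfies
$$\Big|\int\varphi\,d\mu\Big|\lesssim\sum_{P\in\mathcal D_k}\nu_P\,\big\||\varphi|+2^{-k}|\nabla\varphi|\big\|_{L^\infty(3P)}.\tag{4.1}$$
In particular $\mu_Q\lesssim\tilde\nu_Q$.

**Proposition 6.** *Let $K$ be any matrix-valued Schwartz function with $K(0)=I$. For every finite measure $\mu$ there are numbers $z_Q\ge0$ such that*
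$$\mu_Q\lesssim\tilde\nu_Q\lesssim\tilde t_Q+z_Q,\qquad\#\{Q:z_Q>\lambda\}\lesssim\|\mu\|/\lambda.$$

*Proof.* By scaling let $Q\in\mathcal D_0$. Let $J\ge4$ be an integer. Constants are independent of $J$ until we fix it.

Put $B=2^JQ$, let $c$ attain $W(B)$, and put $\delta=2^JW(B)$. If $\varphi$ is Lipschitz and vanishes outside $B$, then
$$\Big|\int\varphi\,d\mu-\varphi(c)\mu(B)\Big|\le\operatorname{Lip}(\varphi)\,\delta.\tag{4.2}$$
If $c\notin3Q$, this gives $\nu_Q\le\delta$.

Suppose $c\in3Q$. Then (4.2) gives $\nu_Q\lesssim\delta+|\mu(B)|$. Let $\chi$ be a cutoff that equals $1$ on $\frac12B$, vanishes outside $B$, and has $|\nabla\chi|\lesssim1$. Apply (4.2) to the entries of $\chi K(\cdot-c)^T$, which equals $I$ at $c$. We get
$$|\mu(B)|\lesssim\delta+\Big|\int K(y-c)^Td\mu\Big|+\Big|\int(1-\chi)K(y-c)^Td\mu\Big|.$$
The first integral is $O(\tilde t_Q)$. In the second, the integrand vanishes unless $|y-c|\gtrsim2^J$. So it and its gradient are $O(2^{-J}\rho_{QP})$ on $3P$, and (4.1) bounds the integral by $C2^{-J}\tilde\nu_Q$.

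In both cases,
$$\nu_Q\lesssim2^JW(2^JQ)+\tilde t_Q+2^{-J}\tilde\nu_Q.$$
Apply the tilde operation and use $\tilde{\tilde\nu}\lesssim\tilde\nu\lesssim\|\mu\|$. Now fix $J$ so large that the last term can be absorbed. This gives
$$\tilde\nu_Q\lesssim\tilde t_Q+\sum_{P\in\mathcal D_0}\rho_{QP}W(2^JP).$$

There are $O(2^{in})$ cubes $P$ with $2^i\le1+|x_P-x_Q|<2^{i+1}$. Each satisfies $2^JP\subset2^{i+J+1}Q$, and so $W(2^JP)\le2^{i+1}W(2^{i+J+1}Q)$. Since $L\ge2n+3$, the last sum is at most a constant times
$$z_Q:=\sum_{j\ge0}2^{-j(n+2)}W(2^jQ).$$
If $z_Q>\lambda$, then $W(2^jQ)>2^{j(n+1)}\lambda/2$ for some $j$. Apply Lemma 5 and sum over $j$. ∎

**Proof of Theorem 2.** Take $L\ge a+n+1$. The $i$-th largest $z_Q$ is $O(\|\mu\|/i)$. Since $r'>1$, we get $\|z\|_{\ell^{r'}(\mathcal D)}\lesssim\|\mu\|$. By (F1), $\|(v_Q)\|_{\ell^r(\mathcal D)}\lesssim\|v\|_{\dot B^{n/r}_{r,r}}$.

Proposition 6, Hölder's inequality and the symmetry of the tilde operation now give (3.1) with
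$$N'=N,\qquad\Lambda=C\|v\|_{\dot B^{n/r}_{r,r}},\qquad\gamma=C\tilde v.$$
For $x\in Q\in\mathcal D_j$ we have $\Gamma_j(x)\lesssim\tilde v_Q\lesssim\Delta_j^*v(x)$. Lemma 4 gives $u$, and (F1) gives the bounds in $Y$. ∎

By (F2), this proves Theorem 1 for all Triebel–Lizorkin spaces and for Besov spaces with $q<\infty$.

**Proof of Theorem 3.** Construct $K$ as in §2, with $\mathcal L(\xi)^T\mathcal L(\xi)$ in place of $\Pi(\xi)$ and with a nonzero radial $\eta\ge0$ supported in the annulus. Cocancellation makes $G_0$ positive definite, so $K(0)=I$. The columns of $K$ have the form $\mathcal L(D)^*\phi$ with $\phi$ Schwartz. Hence $t_Q=0$ for all $Q$, and Proposition 6 applies. By (4.1), the wavelet coefficients are also $O(\tilde\nu_Q)$. ∎

## 5. Dual regularization at the endpoint

At the endpoint $q=\infty$, the family $(v_Q)$ need not tend to zero across scales. A weak-$\ell^1$ remainder is then too large, and we need a second regularization.

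Let $H_t$ be the heat kernel and put $f_k=H_{4^{-k}}*\mu$. Define
$$V_k=\max_{\|\varphi\|_\infty\le1}\langle H_{4^{-k}}*\varphi,\mu\rangle=\|f_k\|_1\le\|\mu\|.$$
The maximum is attained at $\varphi=f_k/|f_k|$.

Let $J\ge2$ be an integer. For $Q\in\mathcal D_k$ write $f_k=H*f_{k+J}$, where $H=H_{4^{-k}-4^{-k-J}}$, and put
$$a_Q=\int_Q|f_k|,\qquad b_Q=\int_Q|f_{k+J}|=\sum_{R\in\mathrm{ch}_J(Q)}a_R,$$
$$d_Q=\int_Q\big(H*|f_{k+J}|-|f_k|\big)\ge0,\qquad\tau_Q=\sum_{j=1}^J\ \sum_{P\in\mathrm{ch}_j(Q)}\tilde t_P.$$
Since $\sum_{Q\in\mathcal D_k}d_Q=V_{k+J}-V_k$, telescoping gives
$$\sum_{Q\in\mathcal D}d_Q\le J\|\mu\|.\tag{5.1}$$
Also $\mu_Q\lesssim\tilde a_Q$, because $\hat\psi(\xi)e^{|\xi|^2}$ is a Schwartz function.

**Lemma 7.** *There is $C_1$, independent of $J$, such that $b_Q\le C_1(a_Q+d_Q)$ and*
$$a_R\le C_1\big(J^{-1}\tilde b_Q+d_Q+\tau_Q\big)\qquad\text{for all }R\in\mathrm{ch}_J(Q).$$

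*Proof.* By scaling let $k=0$, and put $g=f_J$. We have $H(x-y)\ge c_n>0$ for $x\in Q$ and $y\in3Q$. Hence $b_Q\lesssim\int_QH*|g|=a_Q+d_Q$.

Choose $x\in Q$ with $H*|g|(x)-|f_0(x)|\le d_Q$. Let $e$ be a unit vector with $e\cdot f_0(x)=|f_0(x)|$, that is, the value at $x$ of the dual maximizer. Then
$$\int H(x-y)\big(|g(y)|-e\cdot g(y)\big)\,dy\le d_Q.$$
The integrand is nonnegative, so
$$\int_{3Q}(|g|-e\cdot g)\lesssim d_Q.\tag{5.2}$$

Let $c=x_R$ and $\kappa=\mathbf 1_{[-1,1]^n}$. Define the logarithmic averages
$$\zeta(y)=\frac1J\sum_{j=1}^J\kappa(2^j(y-c)),\qquad\Phi(y)=\frac1J\sum_{j=1}^JK(2^j(y-c)).$$
Then $\mathbf 1_R\le\zeta\le\mathbf 1_{3Q}$. Since $K(0)=I$, we have $|K(y)-\kappa(y)I|\lesssim\min(|y|,|y|^{-L})$. Summing two geometric series gives
$$|\Phi(y)-\zeta(y)I|\lesssim J^{-1}(1+|y-c|)^{-L}.$$
Together with (5.2), this yields
$$a_R\le\int\zeta|g|\le Cd_Q+e\cdot\int\zeta g\le Cd_Q+CJ^{-1}\tilde b_Q+\Big|\int\Phi^Tg\Big|.$$

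It remains to bound the last term. For $1\le j\le J$,
$$\int K(2^j(y-c))^Tg(y)\,dy=\int H_{4^{-J}}(c-c')\Big(\int K(2^j(y-c'))^Td\mu(y)\Big)dc'.$$
The Gaussian has scale $2^{-J}\le2^{-j}$. So this expression is $O(\tilde t_P)$, where $P\in\mathrm{ch}_j(Q)$ contains $c$. Hence $|\int\Phi^Tg|\lesssim\tau_Q$. ∎

**Proposition 8.** *Let $1\le r<\infty$, $M>n$, $B\ge1$ and $L\ge M+n+1$. There is $J_0$ such that the following holds for each $J\ge J_0$. Let $\omega_Q\ge v_Q$ be a bounded family such that, for all $k$ and all $P,Q\in\mathcal D_k$,*
$$\omega_P\le B(1+2^k|x_P-x_Q|)^M\omega_Q,\tag{W1}$$
$$\sum_{R\in\mathrm{ch}_J(Q)}\omega_R^r\le B^r\omega_Q^r.\tag{W2}$$
*Call $Q$* active *if $\omega_R>\omega_Q/J$ for some $R\in\mathrm{ch}_J(Q)$. Let $\alpha_P$ be the sum of $\omega_Q$ over the active cubes $Q$ among the first $J$ ancestors of $P$. Then (3.1) holds with $\Lambda=C_J\|\omega\|_\infty$ and $\gamma=C_J\tilde\alpha$.*

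*Proof.* We claim that, with $C$ independent of $J$,
$$\sum_{R\in\mathrm{ch}_J(Q)}\omega_Ra_R\le CJ^{-1/r}\omega_Q\tilde b_Q+C_J\,\omega_Q(d_Q+\tau_Q)\mathbf 1_{Q\text{ active}}.\tag{5.3}$$
If $Q$ is not active, the left side is at most $\omega_Qb_Q/J$.

If $Q$ is active, put $a_R'=\min(a_R,C_1\tilde b_Q/J)$. Hölder's inequality and (W2) give
$$\sum_R\omega_Ra_R'\le B\omega_Q\Big(\sum_Ra_R'\Big)^{1-1/r}\Big(\max_Ra'_R\Big)^{1/r}\le CJ^{-1/r}\omega_Q\tilde b_Q.$$
By Lemma 7, $a_R-a_R'\le C_1(d_Q+\tau_Q)$. There are $2^{Jn}$ cubes $R$, each with $\omega_R\le B\omega_Q$. This proves (5.3).

Put $S_k=\sum_{Q\in\mathcal D_k}\omega_Qa_Q$, so that $S_k\le\|\omega\|_\infty\|\mu\|$. By (W1), $\tilde\omega\lesssim\omega$. Hence, uniformly in $J$,
$$\sum_{Q\in\mathcal D_k}\omega_Q\tilde b_Q\lesssim\sum_{Q\in\mathcal D_k}\omega_Qb_Q\lesssim S_k+\sum_{Q\in\mathcal D_k}\omega_Qd_Q.$$
Sum (5.3) over $\mathcal D_k$. For all large $J$ we obtain
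$$S_{k+J}\le\tfrac12S_k+C_J\sum_{Q\in\mathcal D_k}\omega_Q\big(d_Q+\tau_Q\mathbf 1_{Q\text{ active}}\big).$$

Now sum over $-N-J\le k\le N-J$. Absorb the terms $\frac12S_k$ with $|k|\le N$ into the left side. At most $J$ such terms remain, each bounded by $\|\omega\|_\infty\|\mu\|$. Using (5.1), we get
$$\sum_{|k|\le N}S_k\le C_J\|\omega\|_\infty\|\mu\|+C_J\sum_{|j|\le N+J}\sum_{P\in\mathcal D_j}\alpha_P\tilde t_P.$$
Finally, $\sum_{\mathcal D_k}v_Q\mu_Q\lesssim\sum_{\mathcal D_k}\omega_Q\tilde a_Q\lesssim S_k$, and $\sum_{\mathcal D_j}\alpha_P\tilde t_P=\sum_{\mathcal D_j}\tilde\alpha_Pt_P$. ∎

## 6. The remaining cases of Theorem 1

### 6.1. An admissible weight

Suppose that $\sup_j\|(v_P)\|_{\ell^r(\mathcal D_j)}<\infty$. For $Q\in\mathcal D_k$ define
$$\omega_Q^r=\sum_{j\ge k}2^{-(j-k)/J}\sum_{P\in\mathcal D_j}\frac{v_P^r}{(1+2^k|x_Q-x_P|)^{M}}.\tag{6.1}$$
Then
$$v_Q\le\omega_Q\le C_J\sup_j\|(v_P)\|_{\ell^r(\mathcal D_j)},$$
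and (W1) holds with $B=1$ by the triangle inequality.

Uniformly in $i\ge0$ and $y\in\mathbb R^n$,
$$\sum_{R\in\mathrm{ch}_i(Q)}(1+2^{k+i}|x_R-y|)^{-M}\lesssim(1+2^k|x_Q-y|)^{-M}.$$
Indeed, the left side is always $O(1)$, because $M>n$. If $2^k|x_Q-y|>\sqrt n$, each of its $2^{in}$ terms is $O((2^{k+i}|x_Q-y|)^{-M})$.

Since $2^{i/J}\le2$ for $i\le J$, it follows that
$$\sum_{R\in\mathrm{ch}_i(Q)}\omega_R^r\le C\omega_Q^r\qquad(0\le i\le J),\tag{6.2}$$
with $C$ independent of $J$. So (W1) and (W2) hold with a constant $B$ independent of $J$. We may therefore fix $J\ge J_0$ afterwards.

### 6.2. The Besov endpoint

Let $v\in X=\dot B^{n/p}_{p,\infty}$ with $0<p<\infty$. Take $r=\max(1,p)$ and $M>nr/p$, and fix $J\ge J_0$. By (F1), $\sup_j\|(v_P)\|_{\ell^p(\mathcal D_j)}\lesssim\|v\|_X$.

Raise (6.1) to the power $p/r\le1$, use subadditivity, and sum over $Q\in\mathcal D_k$. This gives
$$\sup_k\|\omega\|_{\ell^p(\mathcal D_k)}\lesssim\|v\|_X.$$
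The same bound follows for $\alpha$ and for $\gamma=C\tilde\alpha$. Hence $2^{jn/p}\|\Gamma_j\|_p\lesssim\|v\|_X$ for all $j$. Proposition 8 and Lemma 4 give the required $u$. ∎

### 6.3. Sobolev–Lorentz spaces

Let $s=n/p$ and $g=|D|^sv\in L^{p,q}$, and put $G=\mathcal Mg$. For $P\in\mathcal D_j$,
$$v_P\lesssim2^{-js}\inf_PG.\tag{6.3}$$
Hence $\#\{P\in\mathcal D_j:v_P>\lambda\}\lesssim\lambda^{-p}\|g\|_{p,q}^p$. Take $r=2p$ and $M=r(n+1)$. Then $\sup_j\|(v_P)\|_{\ell^r(\mathcal D_j)}\lesssim\|g\|_{p,q}$.

*Step 1: a larger weight.* With $\omega$ from (6.1), put
$$m_Q=\sup_{Q'\in\mathcal D,\ Q'\supseteq Q}\ell(Q')^{-s}\omega_{Q'},\qquad\hat\omega_Q=\ell(Q)^sm_Q.$$
Then $\omega_Q\le\hat\omega_Q\le\|\omega\|_\infty$. Comparing ancestors of the same generation shows that $\hat\omega$ satisfies (W1) with $B=(1+\sqrt n)^M$. Since $sr=2n$, (6.2) gives
$$\sum_{R\in\mathrm{ch}_J(Q)}\hat\omega_R^r\le2^{-Jn}\hat\omega_Q^r+\sum_{i=1}^J2^{-(J-i)n}\sum_{P\in\mathrm{ch}_i(Q)}\omega_P^r\le C\hat\omega_Q^r,$$
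with $C$ independent of $J$.

Fix $J\ge J_0$ with $2^{Js}\ge2J$. Apply Proposition 8 to $\hat\omega$, and then Lemma 4. We obtain $u$ with $Au=Av$ and $\|u\|_\infty\lesssim\|g\|_{p,q}$. By (3.2) and the definition of $\alpha$,
$$\sum_k\big||D|^s\Delta_k^2(u-v)(x)\big|\lesssim\sum_j2^{js}\Gamma_j(x)\lesssim Z(x):=\sum_{Q\text{ active}}m_Q\Big(1+\frac{|x-x_Q|}{\ell(Q)}\Big)^{-L}.$$
It remains to prove $\|Z\|_{p,q}\lesssim\|g\|_{p,q}$.

*Step 2: a maximal estimate.* Put
$$m^*(x)=\sup_{Q\ni x}m_Q=\sup_{Q\ni x}\ell(Q)^{-s}\omega_Q.$$
Choose $\theta\in(1,p)$ with $n/\theta-s<1/(rJ)$. Raise (6.1) to the power $\theta/r<1$. By (6.3), $v_P^\theta\lesssim2^{j(n-s\theta)}\int_PG^\theta$. For $x\in Q\in\mathcal D_k$ we get
$$(2^{ks}\omega_Q)^\theta\lesssim\sum_{j\ge k}2^{(j-k)(n-s\theta-\theta/(rJ))}\,\mathcal M(G^\theta)(x)\lesssim\mathcal M(G^\theta)(x).$$
By (F4), $\|m^*\|_{p,q}\lesssim\|g\|_{p,q}$.

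*Step 3: summing over active cubes.* For each active $Q$ choose $R(Q)\in\mathrm{ch}_J(Q)$ with $\hat\omega_{R(Q)}>\hat\omega_Q/J$. Then $m_{R(Q)}\ge2m_Q$, by the choice of $J$.

Fix $x$ and a residue class modulo $J$. Consider the active cubes $Q$ with $x\in R(Q)$ whose generation lies in that class. If $Q_2\subsetneq Q_1$ are two of them, then $Q_2\subset R(Q_1)$. Since $m$ increases on passing to subcubes, $m_{Q_2}\ge2m_{Q_1}$. Therefore
$$\sum_{Q\text{ active}}m_Q\mathbf 1_{R(Q)}\le2J\,m^*.$$
For $0\le\phi\in L^{p',q'}$, using $|Q|=2^{Jn}|R(Q)|$, we conclude that
$$\int Z\phi\lesssim\sum_{Q\text{ active}}m_Q|Q|\inf_Q\mathcal M\phi\lesssim\int m^*\,\mathcal M\phi\lesssim\|g\|_{p,q}\|\phi\|_{p',q'}.$$
Duality gives the bound on $Z$. This completes the proof of Theorem 1. ∎

To obtain (1.1), apply the theorem with $A=\operatorname{div}$, $p=n$, $q=\infty$ and $v=\nabla\Delta^{-1}f$. No polynomial terms remain in $\nabla u$ or in $\operatorname{div}u-f$. Indeed, derivatives of bounded functions and elements of $L^{n,\infty}$ both give limit $0$ when tested against $R^{-n}\phi(\cdot/R)$, for any $\phi\in C_c^\infty$, as $R\to\infty$. The only polynomial with this property is $0$.

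## 7. Sharpness

**The condition $p<\infty$.** Let
$$g(t)=\sum_{j\ge1}j^{-1}\cos(2^jt),\qquad v=g(x_1)\,dx_2\wedge\dots\wedge dx_{l+1}.$$
Then $v\in\dot B^0_{\infty,q}$ for every $q>1$. Suppose $du=dv$ with $u$ bounded.

Average the translates of $u$ over large cubes in $(x_2,\dots,x_n)$ and take a weak-$*$ limit. This gives a bounded form $\bar u(x_1)$ with $d\bar u=dv$. Its $dx_2\wedge\dots\wedge dx_{l+1}$ coefficient differs from $g$ by a polynomial. That polynomial has bounded averages over periods of $g$, so it is constant. Thus $g$ is bounded. This is impossible, since its Fejér means at $0$ tend to infinity.

**The condition (S).** Suppose $A$ has constant rank and some $e\neq0$ is orthogonal to every $\ker A(\xi)$. Then $e=A(\xi)^Tb(\xi)$ with $b$ smooth away from $0$. So $Au=Av$ forces $e\cdot u=e\cdot v$ modulo polynomials. Theorem 1 then fails in every space $X$ not contained in $L^\infty$ modulo polynomials.
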